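\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\fpt}{\mathrm{FPT}}
\newcommand{\Wone}{\mathrm{W[1]}}
\newcommand{\mincsp}{\textup{\textsc{MinCSP}}}
\newcommand{\odds}{\textup{\textsc{Odd Set}}}
\newcommand{\evens}{\textup{\textsc{Even Set}}}
\newcommand{\ncp}{\textup{\textsc{Nearest Codeword}}}
\newcommand{\mdp}{\textup{\textsc{Minimum Distance}}}
\newcommand{\clique}{\textup{\textsc{Clique}}}
\newcommand{\mcs}{\textup{\textsc{Monotone Circuit Satisfiability}}}
\newcommand{\problem}[3]{\begin{center}\fbox{\parbox{0.9\textwidth}{#1\\
\emph{Instance:} #2\\ \emph{Problem:} #3}}\end{center}}

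\title{Total Fixed-parameter Inapproximability\\ of Odd Set and Boolean MinCSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite set $\Gamma$ of Boolean relations, $\mincsp(\Gamma)$ is the problem of violating as few constraints as possible in a given list of constraints over $\Gamma$. Bonnet, Egri, Lin, and Marx determined when it has a constant-factor fixed-parameter (FP-) approximation, the parameter $k$ being the number of violated constraints. Their result leaves room for an intermediate case, in which a ratio such as $k$ or $2^k$ is achievable although a constant is not. We show that this case does not occur. For every finite $\Gamma$,
\begin{itemize}
\item either $\mincsp(\Gamma)$ has a constant-factor FP-approximation;
\item or it has no FP-approximation with ratio $g(k)\cdot\log^{O(1)}n$ for any computable $g$, unless $\fpt=\Wone$.
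\end{itemize}
With randomized reductions, the second bound improves to $g(k)\cdot n^{o(1)}$. We obtain the dichotomy by proving these bounds for \odds{} and \evens{}, and more generally for \ncp{} and \mdp{} over every finite field. Earlier work excluded ratios polylogarithmic in $k$ for \odds{} and constant ratios for \evens{}.
\end{abstract}

\section{Introduction}

A Boolean constraint satisfaction problem (CSP) is specified by a finite set $\Gamma$ of relations over $\{0,1\}$. An instance applies relations of $\Gamma$ to tuples of variables, and the task is to satisfy all the resulting constraints. When this is impossible, it is natural to ask how few constraints have to be given up. This optimization problem, $\mincsp(\Gamma)$, includes minimum cut, graph bipartization, and the decoding of linear codes as special cases.

The family is structured enough to admit complete classifications. Schaefer~\cite{Sch} classified the decision problems, and Khanna et al.~\cite{KSTW} classified the polynomial-time approximability of $\mincsp(\Gamma)$. More recently, Kim et al.~\cite{KKPW} determined when $\mincsp(\Gamma)$ is fixed-parameter tractable (FPT), that is, when a solution of cost at most $k$ can be found in time $f(k)\cdot n^{O(1)}$ on instances of size $n$.

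Fixed-parameter approximation relaxes the running time and the quality of the solution together. An \emph{FP-approximation with ratio $\rho(k,n)$} receives an instance of size $n$ and an integer $k\ge1$, and runs in time $f(k)\cdot n^{O(1)}$ for a computable $f$. It either outputs a solution of cost at most $\rho(k,n)\cdot k$, or correctly reports that the optimum exceeds $k$. A problem is \emph{fixed-parameter approximable} if some computable ratio $g(k)$ can be achieved, and \emph{totally inapproximable} otherwise.

Bonnet, Egri, Lin, and Marx~\cite{BELM} gave a constant-factor FP-approximation for $\mincsp(\Gamma)$ when $\Gamma$ is 0-valid, 1-valid, bijunctive, or IHS-B (see Section~\ref{sec:prelim} for the definitions). They proved that no other language has one, unless $\fpt=\Wone$. For the hard languages that are not affine they also proved total inapproximability. For the hard affine languages, however, their lower bound stops at ratio $\log^{O(1)}k$, so their theorem does not say which Boolean $\mincsp$s are fixed-parameter approximable. Our main result answers this question and also excludes ratios that grow with $n$.

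\begin{theorem}\label{th:main}
Let $\Gamma$ be a finite Boolean constraint language. If $\Gamma$ is 0-valid, 1-valid, bijunctive, or IHS-B, then $\mincsp(\Gamma)$ has a constant-factor FP-approximation~\cite{BELM}. Otherwise, the following hold for every computable function $g$.
\begin{enumerate}
\item For every constant $c$, the problem has no FP-approximation with ratio $g(k)\cdot\log^c n$, unless $\fpt=\Wone$.
\item For every computable unbounded $\omega:\mathbb N\to\mathbb N^+$, the problem has no FP-approximation with ratio $g(k)\cdot n^{1/\omega(k)}$, unless \clique{} has a randomized FPT algorithm.
\end{enumerate}
\end{theorem}

The second statement covers every ratio $n^{\varepsilon(n)}$ where $\varepsilon$ is computable and decreases to $0$, for example $2^{\log^{0.99}n}$. Indeed, such a ratio is at most $g(k)\cdot n^{1/k}$ for a suitable $g$.

The hard affine cases are equivalent to \odds{}: find a smallest set that meets each member of a given set system in an odd number of elements. This is the binary case of \ncp{}. Its homogeneous counterpart, \evens{}, is the binary case of \mdp{}. The parameterized study of these problems goes back to Downey et al.~\cite{DFVW}. Bhattacharyya et al.~\cite{BBE} used the gap of~\cite{BELM} to show that approximating \evens{} within any constant is $\Wone$-hard under randomized reductions, and Bennett et al.~\cite{BCGR} extended this to all finite fields. Deterministic reductions, again for constant ratios, were found in 2026 by Guruswami and Ren~\cite{GR} and by Hirahara et al.~\cite{HLLO}. Another line of work~\cite{Man,LLL,GLZ} studies the running time needed for a constant ratio, under exponential-time hypotheses. Polynomial ratios are known to be NP-hard for \ncp{} (see~\cite{Song}), but NP-hardness does not exclude FP-approximations. To our knowledge, total inapproximability was not known for any of these problems.

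\begin{theorem}\label{th:codes}
Statements 1 and 2 of Theorem~\ref{th:main} hold for \odds{}, for \evens{}, and for \ncp{} and \mdp{} over every fixed finite field.
\end{theorem}

Theorem~\ref{th:codes} is the new part of the classification. It rests on a reduction that starts from a code of length $m$ whose distance is either at most $s$ or at least $s+1$. The reduction outputs a code of length $m^{O(1)}$ whose distance is either $O(s^4)$ or $m^{\Omega(1/s^2)}$, respectively.

The outline of this reduction comes from~\cite[Section~6.2]{BELM}. There, coordinates are the edges of a bipartite graph derived from Lin's threshold graphs~\cite{Lin}, and a local code is imposed at each vertex, as in a Tanner code~\cite{Tan}. A biclique carries a light codeword, while the support of any nonzero codeword is a subgraph with large degrees on both sides. The analysis in~\cite{BELM} bounds the size of this subgraph using only the absence of a certain biclique. This gives a lower bound that is polynomial in the weight of the light codeword, and so cannot give total inapproximability. We change two things. First, the input code itself is the local code on one side. Second, the threshold graph is replaced by an edge coloring in which \emph{every} small subgraph with the relevant degrees is absent. A random coloring has this property up to size $m^{\Omega(1/s^2)}$, and we construct deterministically one that has it up to size $(\log m)^{1/9}$.

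We do not know how to prove the second statement of Theorem~\ref{th:main} by a deterministic reduction, nor how to exclude ratio $n^{\varepsilon}$ for a fixed $\varepsilon>0$.

Section~\ref{sec:prelim} fixes the definitions and the form of our reductions. Section~\ref{sec:coclones} reduces Theorem~\ref{th:main} to five specific languages. Section~\ref{sec:codes} proves Theorem~\ref{th:codes}, which settles the two affine ones, and Section~\ref{sec:horn} treats the other three.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary unless a base is shown, and $[n]=\{1,\dots,n\}$. The optimum cost of an instance $I$ is $\opt(I)$. The problem \clique{} asks whether a graph $G$ has a clique on $k$ vertices. It is $\Wone$-complete with parameter $k$, and we always assume $k\ge2$.

\medskip\noindent\textbf{Constraint languages.}
A \emph{constraint language} $\Gamma$ is a finite set of Boolean relations. A \emph{constraint} over $\Gamma$ is a relation of $\Gamma$ applied to a tuple of variables.

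\problem{$\mincsp(\Gamma)$}{A multiset of constraints over $\Gamma$.}{Find an assignment that violates the fewest constraints.}

The language is \emph{0-valid} (\emph{1-valid}) if each of its relations contains the all-zero (all-one) tuple. It is \emph{bijunctive} if each relation is a conjunction of clauses with at most two literals, and \emph{affine} if each relation is defined by linear equations over $\F_2$. It is \emph{IHS-B} if each relation is a conjunction of clauses of the forms $\bar x$, $\bar x\vee y$, and $x_1\vee\dots\vee x_r$, or if this becomes true after exchanging $0$ and $1$ in all relations.

\medskip\noindent\textbf{Codes.}
A \emph{code} of length $m$ over a finite field $\F$ is a subspace $C$ of $\F^m$. It may be given by a basis or by linear equations, since Gaussian elimination converts one into the other. The \emph{weight} of a vector is the size of its support. The \emph{distance} $d(C)$ is the least weight of a nonzero vector of $C$, with $d(\{0\})=\infty$. We use the standard identity $d(C\otimes C')=d(C)\,d(C')$.

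\problem{\mdp{} over $\F$}{A code $C\subseteq\F^m$.}{Find a nonzero vector of $C$ of minimum weight.}

\problem{\ncp{} over $\F$}{A code $C\subseteq\F^m$ and a vector $t\in\F^m$.}{Find $z\in C$ minimizing the weight of $t-z$.}

\evens{} is \mdp{} over $\F_2$, with the equations of the code read as sets.

\medskip\noindent\textbf{Reductions.}
All our lower bounds have the same form, which we describe once.

\begin{definition}\label{def:gap}
A \emph{gap reduction} to a minimization problem consists of computable functions $\kappa,\nu:\mathbb N\to\mathbb N^+$ and an algorithm. Given $k$ and a graph $G$ with $n\ge\nu(k)$ vertices, the algorithm outputs a feasible instance $I$ in time $n^{O(1)}$, where the exponent does not depend on $k$. The reduction has \emph{threshold} $\theta=\theta(k,n)$ if
\begin{itemize}
\item[(yes)] $\opt(I)\le\kappa(k)$ whenever $G$ has a $k$-clique, and
\item[(no)] $\opt(I)>\theta$ whenever $G$ has no $k$-clique.
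\end{itemize}
A randomized reduction must satisfy (yes) always, and (no) with probability at least $2/3$. A problem is \emph{gap-hard} if it has
\begin{itemize}
\item for each integer $c\ge1$, a deterministic gap reduction with threshold $\log^c n$, and
\item a randomized gap reduction with threshold $n^{1/\kappa(k)}$.
\end{itemize}
\end{definition}

A deterministic gap reduction with threshold $n^{1/\kappa(k)}$ meets both requirements, after increasing $\nu$ depending on $c$.

\begin{lemma}\label{lem:gap}
Every gap-hard problem satisfies statements 1 and 2 of Theorem~\ref{th:main}.
\end{lemma}

\begin{proof}
Let $(G,k)$ be an instance of \clique{}. By adding isolated vertices, we can make the number $n$ of vertices exceed $\nu(k)$ and any other computable function of $k$. The reduction in use outputs an instance $I$ of size at most $n^a$, for some constant $a$.

Suppose first that ratio $g(k)\log^c n$ is achievable, where we may assume that $c$ is a positive integer. Use the reduction with threshold $\theta=\log^{c+1}n$, put $K=\kappa(k)$, and ensure that $\log n\ge Kg(K)a^c$. Any solution that the approximation algorithm returns on $(I,K)$ has cost at most $Kg(K)(a\log n)^c\le\theta$. It therefore returns no solution if $G$ has no $k$-clique. If $G$ has one, then $\opt(I)\le K$ and it must return a solution. This decides \clique{} in FPT time.

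Suppose now that ratio $g(k)n^{1/\omega(k)}$ is achievable. Use the randomized reduction, find $K\ge\kappa(k)$ with $\omega(K)\ge2a\kappa(k)$, and ensure that $n^{1/(2\kappa(k))}\ge Kg(K)$. Any solution returned on $(I,K)$ has cost at most $Kg(K)n^{a/\omega(K)}\le n^{1/\kappa(k)}$. The same test decides \clique{} with error probability at most $1/3$.
\end{proof}

A \emph{linear reduction} is a polynomial-time map from feasible instances $I$ of one problem to feasible instances $I'$ of another, such that $\opt(I)\le\opt(I')\le a\cdot\opt(I)$ for a fixed integer $a$. Linear reductions transfer gap-hardness: compose the reductions and replace $\kappa$ by $a\kappa$.

\section{Co-clones and the minimal hard languages}\label{sec:coclones}

A relation is \emph{$\exists\wedge$-definable} from $\Gamma$ if it is obtained from a conjunction of constraints over $\Gamma$ by existentially quantifying some variables. Such definitions change the optimum by at most a constant factor~\cite{KSTW,BELM}.

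\begin{lemma}\label{lem:pp}
If every relation of a language $B$ is $\exists\wedge$-definable from $\Gamma$, then there is a linear reduction from $\mincsp(B)$ to $\mincsp(\Gamma)$.
\end{lemma}

\begin{proof}
Replace each constraint by its definition, with fresh quantified variables, and let $a$ bound the number of constraints in a definition. Fix values for the original variables. The definition of a satisfied constraint can be satisfied entirely. In the definition of a violated constraint, at least one and at most $a$ constraints fail.
\end{proof}

Let $\mathrm{EVEN}^4$ be the relation $x_1\oplus x_2\oplus x_3\oplus x_4=0$, and let $\mathrm{NAE}^3=\{0,1\}^3\setminus\{000,111\}$. The following languages are bases of the co-clones $\mathrm{IL}_2$, $\mathrm{IL}_3$, $\mathrm{IE}_2$, $\mathrm{IV}_2$, and $\mathrm{IN}_2$ of Post's lattice:
\begin{gather*}
B_2=\{\mathrm{EVEN}^4,x,\bar x\},\qquad B_3=\{\mathrm{EVEN}^4,x\oplus y\},\\
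B_E=\{\bar x\vee\bar y\vee z,x,\bar x\},\qquad B_V=\{x\vee y\vee\bar z,x,\bar x\},\qquad B_N=\{\mathrm{NAE}^3\}.
\end{gather*}
In \mcs{}, one has to satisfy a circuit of AND and OR gates while setting as few inputs as possible to true. We need the following facts.

\begin{theorem}[{\cite[Sections 3, 5, and 7]{BELM}}]\label{th:known}
\leavevmode
\begin{enumerate}
\item If $\Gamma$ is not 0-valid, 1-valid, bijunctive, or IHS-B, then for some $B\in\{B_2,B_3,B_E,B_V,B_N\}$ every relation of $B$ is $\exists\wedge$-definable from $\Gamma$.
\item There are linear reductions from \ncp{} over $\F_2$ to \odds{}, to $\mincsp(B_2)$, and to $\mincsp(B_3)$.
\item There are linear reductions from \mcs{} to $\mincsp(B_E)$ and to $\mincsp(B_V)$.
\end{enumerate}
\end{theorem}

The reductions in the last two items preserve the optimum exactly. By the first item and Lemmas~\ref{lem:gap} and~\ref{lem:pp}, Theorem~\ref{th:main} follows from the next statement.

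\begin{theorem}\label{th:five}
$\mincsp(B)$ is gap-hard for each $B\in\{B_2,B_3,B_E,B_V,B_N\}$.
\end{theorem}

We prove it for $B_2$ and $B_3$ in Section~\ref{sec:odd}, and for $B_E$, $B_V$, and $B_N$ in Section~\ref{sec:horn}.

\section{Hardness of Even Set and Odd Set}\label{sec:codes}

Throughout this section, $\F$ is a fixed finite field of characteristic $p$. We first construct the colorings that replace threshold graphs. We then reduce \clique{} to the exact version of \mdp{}, create the gap, and pass to \ncp{}.

\subsection{Colorings without small clusters}\label{sec:coloring}

Fix an integer $s\ge1$ and a power of two $Q$, and put
\[
\ell:=2(s+1)(s+2),\qquad \E:=\F_Q,\qquad X:=\E^{s},\qquad Y:=\E^{2s+1}.
\]
The field $\E$ is used only for indexing and is unrelated to $\F$. We view $X\times Y$ as a table, and call its elements \emph{cells}. Cell $(x,y)$ lies in \emph{row} $x$ and \emph{column} $y$. A \emph{coloring} is a map $P:X\times Y\to\E^2$. A \emph{strip} is the set of all cells that have a given row and a given color.

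\begin{definition}
A nonempty set $S$ of cells is a \emph{cluster} of $P$ if
\begin{itemize}
\item[(C1)] every column that meets $S$ contains at least $s+1$ cells of $S$, and
\item[(C2)] every strip that meets $S$ contains at least $\ell$ cells of $S$.
\end{itemize}
The coloring is \emph{$h$-sparse} if every cluster has more than $h$ cells.
\end{definition}

\begin{theorem}\label{th:coloring}
\leavevmode
\begin{enumerate}
\item If $h\le\frac12Q^{1/(4s+4)}$, then a uniformly random coloring is $h$-sparse with probability at least $2/3$.
\item If $h\ge\max\{3s+1,100\}$ is an integer and $Q\ge2^{h^5}$, then an $h$-sparse coloring can be computed deterministically in time $2^{O(h^8\log h)}\cdot Q^{O(s)}$.
\end{enumerate}
\end{theorem}

Both statements come from one count: a cluster imposes more equations on $P$ than it has parameters.

A \emph{pattern} of size $e\ge1$ is a pair $(\pi,\pi')$ of partitions of $[e]$, where the blocks of $\pi$ have size at least $s+1$ and the blocks of $\pi'$ have size at least $\ell$. There are at most $e^{2e}$ patterns of size $e$. Suppose we choose a column for each block of $\pi$, and a row and a color for each block of $\pi'$. This choice is a vector $\xi\in\E^v$, where
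\begin{equation}\label{eq:count}
v=(2s+1)|\pi|+(s+2)|\pi'|\le\frac{2s+1}{s+1}\,e+\frac{s+2}{\ell}\,e=2e-\frac{e}{2s+2}.
\end{equation}
Through the two blocks containing $i\in[e]$, the vector $\xi$ determines a cell $z_i(\xi)\in\E^{3s+1}$ and a color $\alpha_i(\xi)\in\E^2$. All their coordinates are entries of $\xi$. We say that $\xi$ \emph{realizes} the pattern in $P$ if the cells $z_1(\xi),\dots,z_e(\xi)$ are distinct and
\begin{equation}\label{eq:real}
P(z_i(\xi))=\alpha_i(\xi)\qquad\text{for all }i\in[e].
\end{equation}
Given a cluster with $e$ cells, number the cells and group them once by column and once by strip. This gives a pattern of size $e$ together with a realization. Hence $P$ is $h$-sparse if no pattern of size at most $h$ is realized in it.

\begin{proof}[Proof (of Theorem~\ref{th:coloring}(1))]
Fix a pattern of size $e$ and a vector $\xi$ whose $e$ cells are distinct. Then \eqref{eq:real} holds with probability $Q^{-2e}$. By \eqref{eq:count} and the union bound, the probability that some pattern of size at most $h$ is realized is at most
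\[
\sum_{1\le e\le h}e^{2e}\,Q^{-e/(2s+2)}\le\sum_{e\ge1}\bigl(h^2Q^{-1/(2s+2)}\bigr)^e\le\sum_{e\ge1}4^{-e}=\frac13.\qedhere
\]
\end{proof}

For the second statement we take $P$ to be a sufficiently generic polynomial map. Generic and random polynomials have been used before to avoid bicliques~\cite{BBK} and to build threshold graphs~\cite{BKN}. We find suitable coefficients through an annihilating polynomial, by a dimension count of the kind used by Heintz and Schnorr~\cite{HS}.

\begin{proof}[Proof (of Theorem~\ref{th:coloring}(2))]
\textbf{A family of colorings.}
Fix $T\subseteq\E$ with $|T|=h^3$. For $\tau\in T$ and a cell $z\in\E^{3s+1}$, let
\[
\lambda_\tau(z):=z[1]+\tau z[2]+\dots+\tau^{3s}z[3s+1].
\]
Two distinct cells have the same value under $\lambda_\tau$ for at most $3s$ choices of $\tau$. Since $3s\binom h2<h^3$, every set of at most $h$ cells is mapped injectively by some $\lambda_\tau$.

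Let $M:=2h^4$. A vector $\gamma\in\E^M$, with entries $\gamma_{\beta,\tau,j}$ for $\beta\in\{1,2\}$, $\tau\in T$, and $0\le j<h$, defines a coloring $P_\gamma$ by
\[
P_\gamma(z)[\beta]:=\sum_{\tau\in T}\sum_{j=0}^{h-1}\gamma_{\beta,\tau,j}\,\lambda_\tau(z)^j .
\]
Put $R:=(Mh^2)^M$.

\begin{claim}\label{cl:ann}
Given a pattern of size $e\le h$ and $\tau\in T$, one can compute with $R^{O(M)}$ operations in $\E$ a nonzero polynomial $\Psi$ in $M$ variables, of degree less than $R$ in each, with the following property. If $\xi$ realizes the pattern in $P_\gamma$ and the values $\lambda_\tau(z_i(\xi))$, $i\in[e]$, are distinct, then $\Psi(\gamma)=0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:ann}]
Call the $2e$ entries $\gamma_{\beta,\tau,j}$ with the given $\tau$ and $j<e$ the \emph{pivots}. Let $\eta$ be the vector of the other $M-2e$ entries of $\gamma$. For each $\beta$, the $\beta$-th coordinates of \eqref{eq:real} form a system of $e$ linear equations in $e$ pivots. Its matrix is the Vandermonde matrix $\bigl(\lambda_\tau(z_i(\xi))^j\bigr)_{i,j}$, whose determinant $\Delta(\xi)$ is a polynomial of degree at most $\binom e2$. Its right-hand sides are polynomials in $(\xi,\eta)$ of degree at most $h$.

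Renumber the entries of $\gamma$ as $\gamma_1,\dots,\gamma_M$. There are polynomials $G_1,\dots,G_M$ such that \eqref{eq:real} implies
\begin{equation}\label{eq:cramer}
\Delta(\xi)\,\gamma_r=G_r(\xi,\eta)\qquad\text{for all }r\in[M].
\end{equation}
For a pivot, $G_r$ is given by Cramer's rule. For any other entry, $G_r$ is $\Delta$ times the corresponding variable of $\eta$. All of $\Delta,G_1,\dots,G_M$ have degree at most $\binom h2+h\le h^2$. By \eqref{eq:count} we have $v<2e$, so these polynomials involve only $v+M-2e\le M-1$ variables.

Write $\Psi=\sum_a\psi_a\prod_r\gamma_r^{a_r}$, where $a$ ranges over $\{0,\dots,R-1\}^M$ and the $\psi_a$ are unknown. Consider
\[
\widetilde\Psi:=\sum_a\psi_a\,\Delta^{M(R-1)-\sum_r a_r}\prod_{r=1}^M G_r^{a_r}.
\]
This polynomial in $(\xi,\eta)$ has degree less than $MRh^2$. Requiring it to be the zero polynomial thus imposes at most $(MRh^2)^{M-1}<R^M$ homogeneous linear equations on the $R^M$ unknowns. We write down this system and find a nonzero solution by Gaussian elimination, using $R^{O(M)}$ operations.

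If $\xi$ and $\gamma$ are as in the claim, then $\Delta(\xi)\ne0$, and \eqref{eq:cramer} gives
\[
0=\widetilde\Psi(\xi,\eta)=\Delta(\xi)^{M(R-1)}\,\Psi(\gamma).
\]
Hence $\Psi(\gamma)=0$.
\renewcommand{\qedsymbol}{$\lrcorner$}
\end{proof}

\textbf{Choice of $\gamma$.}
There are at most $L:=h^{2h+4}$ pairs consisting of a pattern of size at most $h$ and an element of $T$. Compute the polynomial of Claim~\ref{cl:ann} for each pair. Their product is nonzero and has degree less than $LR$ in each variable. For $h\ge100$ we have
\[
\log(LR)=(2h+4)\log h+2h^4(1+6\log h)\le h^5,
\]
so we can fix $A\subseteq\E$ with $|A|=LR$. The product does not vanish on all of $A^M$, and exhaustive search finds $\gamma\in A^M$ at which none of its factors vanishes.

No pattern of size at most $h$ is realized in $P_\gamma$. Otherwise some $\lambda_\tau$ would be injective on the cells of the realization, and the corresponding factor would vanish at $\gamma$. Finding $\gamma$ takes $(LR)^{O(M)}=2^{O(h^8\log h)}$ field operations, after which we tabulate $P_\gamma$ on the $Q^{3s+1}$ cells.
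\end{proof}

\subsection{From Clique to Minimum Distance}

Our starting point needs no gap. Deterministic $\Wone$-hardness of \mdp{} is due to Guruswami and Ren~\cite{GR} (see also~\cite{HLLO}), and we claim no novelty for the next lemma. We include a short proof for completeness. It uses Reed--Muller codes, as~\cite{GR} does, and symmetric tensors in the manner of Austrin and Khot~\cite{AK}.

\begin{lemma}\label{lem:exact}
Given $k$ and a graph $G$ with $n\ge p^{2k+2}$ vertices, one can construct in time $n^{O(1)}$ a code $C$ over $\F$, of length between $n$ and $n^3$, such that $d(C)\le p^{2k}$ if and only if $G$ has a $k$-clique.
\end{lemma}

\begin{proof}
\textbf{Construction of $C$.}
Let $r:=\lceil\log_p n\rceil$ and identify $V(G)$ with a subset of $\F_p^r$. Put $W:=\F_p^k\times\F_p^r$, and call $a$ the \emph{head} of $(a,u)\in W$. Let $D$ consist of all $z\in\F^W$ such that $\sum_{w\in W}z(w)\varphi(w)=0$ for every polynomial $\varphi$ over $\F_p$ of degree less than $k(p-1)$. It suffices to impose this for monomials with all exponents below $p$, so $D$ is given by at most $|W|$ equations. It has two classical properties~\cite{DGM}.
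\begin{itemize}
\item[(D1)] For every linear map $\Lambda:\F_p^k\to\F_p^r$, the indicator vector of $\{(a,\Lambda a):a\in\F_p^k\}$ lies in $D$.
\item[(D2)] $d(D)\ge p^k$.
\end{itemize}
For (D1), observe that each monomial of $\varphi(a,\Lambda a)$ has exponent less than $p-1$ in one of the $k$ variables. It therefore sums to zero over $\F_p^k$.

For (D2), we show by induction that for every nonempty $S\subseteq W$, some polynomial of degree at most $(p-1)\log_p|S|$ is nonzero at exactly one point of $S$. If $|S|=1$, take the constant $1$. Otherwise some coordinate takes $j$ values on $S$, with $2\le j\le p$. Let $S'$ be the set of points where it takes its rarest value, so that $|S'|\le|S|/j$. Multiply the polynomial for $S'$ by the $j-1$ linear factors that vanish at the other values. The degree bound holds because $j-1\le(p-1)\log_p j$, by concavity of the logarithm. Consequently, no nonzero vector of $D$ has a support $S$ with $|S|<p^k$.

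Let $\mathbf e_1,\dots,\mathbf e_k$ be the unit vectors of $\F_p^k$. The code $C$ consists of the symmetric matrices $Z\in\F^{W\times W}$ whose rows lie in $D$, and which have $Z(w,w')=0$ whenever
\begin{itemize}
\item[(i)] $w$ and $w'$ are distinct and have the same head, or
\item[(ii)] $w=(\mathbf e_i,u)$ and $w'=(\mathbf e_j,u')$, where $i\ne j$ and $uu'$ is not an edge of $G$.
\end{itemize}
Its length $p^{2k+2r}$ lies between $n$ and $p^{2k+2}n^2\le n^3$.

\textbf{(yes) case.}
Let $u_1,\dots,u_k$ be a clique, define $\Lambda$ by $\Lambda\mathbf e_i=u_i$, and let $z$ be the vector of (D1). Then $zz^{\mathsf T}$ lies in $C$ and has weight $p^{2k}$.

\textbf{(no) case.}
Suppose that a nonzero $Z\in C$ has weight at most $p^{2k}$, and let $S$ be the set of indices of its nonzero rows. By symmetry, each row is supported in $S$. By (D2), we have $|S|\ge p^k$, and the weight of $Z$ is at least $p^k|S|$. Thus $|S|=p^k$ and $Z$ is nonzero on all of $S\times S$. By (i), each of the $p^k$ heads occurs exactly once in $S$. By (ii), the points of $S$ with heads $\mathbf e_1,\dots,\mathbf e_k$ give a $k$-clique.
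\end{proof}

\subsection{From Minimum Distance to its gap version}

The next theorem is the central reduction of the paper.

\begin{theorem}\label{th:amplify}
There is a computable function $\nu$ with the following property. Given $s\ge1$ and a code $C\subseteq\F^m$ with $m\ge\nu(s)$, one can construct in time $m^{O(1)}$ a code $C'$ over $\F$, of length at most $m^5$, such that
\begin{itemize}
\item[(yes)] if $d(C)\le s$, then $d(C')\le216s^4$;
\item[(no)] if $d(C)>s$, then $d(C')>(\log m)^{1/9}$.
\end{itemize}
There is also a randomized construction with the same running time and length, for which (yes) always holds and $d(C)>s$ implies $d(C')>m^{1/(5s(s+1))}$ with probability at least $2/3$.
\end{theorem}

We derive its main consequence first and give its proof afterwards.

\begin{theorem}\label{th:mdp}
\mdp{} over $\F$ is gap-hard.
\end{theorem}

\begin{proof}
Given $(G,k)$ with $n$ large enough in terms of $k$, apply Lemma~\ref{lem:exact} and then Theorem~\ref{th:amplify} with $s=p^{2k}$. Here $n\le m\le n^3$.

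The randomized construction gives threshold $n^{1/\kappa(k)}$ with $\kappa(k)=216s^4$, since $216s^4\ge5s(s+1)$. For threshold $\log^c n$, take the deterministic construction and form the tensor power of $C'$ with $9c$ factors. This takes polynomial time for fixed $c$. The resulting distance is at most $(216s^4)^{9c}$ if $G$ has a $k$-clique, and greater than $\log^c m\ge\log^c n$ otherwise.

To make the instance feasible, take the direct sum with the repetition code of length $n$. This replaces the distance by its minimum with $n$. Neither case is affected, because $n$ exceeds the threshold.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{th:amplify})]
Let $Q$ be the least power of two with $Q^s\ge m$, so that $m^{1/s}\le Q<2m^{1/s}$. We use $\ell$, $X$, and $Y$ from Section~\ref{sec:coloring}, and put $t:=(4s+5)\ell$. For $m$ large enough in terms of $s$, we have
\[
Q\ge\max\{|\F|,t^2\}\qquad\text{and}\qquad|X\times Y|=Q^{3s+1}\le2^{3s+1}m^4\le m^5.
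\]
After appending coordinates that are always zero, we may regard $C$ as a subspace of $\F^X$.

\textbf{Choice of the coloring.}
In the randomized construction, let $P$ be uniformly random and let $h:=m^{1/(5s(s+1))}$. For large $m$ we have $h\le\frac12m^{1/(4s(s+1))}\le\frac12Q^{1/(4s+4)}$. By Theorem~\ref{th:coloring}(1), $P$ is $h$-sparse with probability at least $2/3$.

In the deterministic construction, let $h:=\lfloor(\log m)^{1/9}\rfloor$. For large $m$ we have $h\ge\max\{3s+1,100\}$, and hence $Q\ge2^{h^9/s}\ge2^{h^5}$. Theorem~\ref{th:coloring}(2) gives an $h$-sparse coloring $P$ in time $m^{O(1)}$.

All the lower bounds imposed on $m$ are computable from $s$, and they define $\nu$.

\textbf{Construction of $C'$.}
Let $\F'$ be the smallest extension of $\F$ with at least $|Y|$ elements. Then $|\F'|\le|\F|\cdot|Y|\le Q^{2s+2}$. Identify $Y$ with a subset of $\F'$ in an arbitrary way, and let
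\[
\iota(y):=(1,y,\dots,y^{\ell-1})\in(\F')^\ell.
\]
By the Vandermonde determinant, any $\ell$ of these vectors are linearly independent over $\F'$, and so also over $\F$. The code $C'$ consists of all $Z\in\F^{X\times Y}$ such that
\begin{itemize}
\item[(Z1)] for every $y\in Y$, the column $Z(\cdot,y)$ lies in $C$;
\item[(Z2)] for every $x\in X$ and every color $\alpha$,
\[
\sum_{y\,:\,P(x,y)=\alpha}Z(x,y)\,\iota(y)=0.
\]
\end{itemize}
Expanding (Z2) in a basis of $\F'$ over $\F$ turns these conditions into $m^{O(1)}$ linear equations over $\F$.

\textbf{(yes) case.}
Let $a\in C$ be nonzero with support $U$, where $|U|\le s$. The tuple $(P(x,y))_{x\in U}$ takes at most $Q^{2s}$ values as $y$ ranges over the $Q^{2s+1}$ columns. Hence it is constant on some set $Y_0$ of $Q$ columns. Since $Q\ge t^2$, the number of $t$-element subsets of $Y_0$ is
\[
\binom Qt\ge(Q/t)^t\ge Q^{t/2}>Q^{(2s+2)\ell}\ge|\F'|^\ell.
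\]
Two distinct such subsets therefore have the same sum under $\iota$. The difference of their indicator vectors is a nonzero $b\in\F^Y$ that is supported in $Y_0$, has weight at most $2t$, and satisfies $\sum_yb(y)\iota(y)=0$.

Set $Z(x,y):=a(x)b(y)$. Each column of $Z$ is a multiple of $a$, so (Z1) holds. The rows outside $U$ are zero. For $x\in U$, row $x$ is a multiple of $b$, and its support lies in a single strip by the choice of $Y_0$. So (Z2) holds as well. Thus $Z$ is a nonzero vector of $C'$ of weight at most
\[
2st=4s(s+1)(s+2)(4s+5)\le216s^4.
\]
This argument applies to every coloring $P$.

\textbf{(no) case.}
Suppose that $d(C)>s$ and that $P$ is $h$-sparse. Let $S$ be the support of a nonzero $Z\in C'$. By (Z1), a column that meets $S$ is a nonzero vector of $C$, so it contains at least $s+1$ cells of $S$. By (Z2), a strip that meets $S$ gives a nontrivial linear dependence among the vectors $\iota(y)$, so it contains more than $\ell$ cells of $S$. Hence $S$ is a cluster, and $|S|>h$. In the deterministic construction, this means $|S|\ge h+1>(\log m)^{1/9}$.
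\end{proof}

\subsection{From Minimum Distance to Odd Set}\label{sec:odd}

The last step is the reduction of Goldreich et al.~\cite{GMSS}, with its oracle queries merged into one instance.

\begin{lemma}\label{lem:ncp}
There is a linear reduction from \mdp{} over $\F$ to \ncp{} over $\F$.
\end{lemma}

\begin{proof}
For a nonzero code $C\subseteq\F^m$, consider the affine subspace
\[
A:=\Bigl\{(z_1,\dots,z_m)\in C^m:\ \sum_{j=1}^m z_j[j]=1\Bigr\}\subseteq\F^{m^2}.
\]
Every element of $A$ has a nonzero component $z_j\in C$, so its weight is at least $d(C)$. Conversely, take $z\in C$ of weight $d(C)$, and scale it so that $z[j]=1$ for some $j$. The tuple with $z$ in position $j$ and zeros elsewhere lies in $A$. The least weight in $A$ is thus exactly $d(C)$. By Gaussian elimination, write $A=t-D$ for a vector $t$ and a code $D$. The instance $(D,t)$ has optimum $d(C)$.
\end{proof}

By Theorem~\ref{th:mdp} and Lemma~\ref{lem:ncp}, both \mdp{} and \ncp{} are gap-hard over every finite field. Taking $\F=\F_2$ and using Theorem~\ref{th:known}(2), so are \evens{}, \odds{}, $\mincsp(B_2)$, and $\mincsp(B_3)$. With Lemma~\ref{lem:gap}, this proves Theorem~\ref{th:codes}, as well as the two affine cases of Theorem~\ref{th:five}.

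\section{Hardness of Horn, dual-Horn, and not-all-equal constraints}\label{sec:horn}

The three remaining languages are handled by known arguments, which we put in the form of Definition~\ref{def:gap}. Both reductions are deterministic. The first is Marx's hashing construction for monotone circuits~\cite{Marx}. Guruswami et al.~\cite{GLRZ} observed that this construction yields ratio $n^{o(1)}$.

\begin{lemma}\label{lem:horn}
\mcs{} is gap-hard, and hence so are $\mincsp(B_E)$ and $\mincsp(B_V)$.
\end{lemma}

\begin{proof}
Given $(G,k)$, let $q$ be the least power of two with $q^k\ge n$. Identify the vertices of $G$ with distinct polynomials over $\F_q$ of degree less than $k$. Introduce an input $x_u$ for each vertex $u$, and form the circuit
\[
\Bigl(\bigwedge_{u\in V(G)}x_u\Bigr)\ \vee\
\bigwedge_{\tau\in\F_q}\ \bigvee_{a\in\F_q^k}\ \bigwedge_{1\le i<j\le k}\
\bigvee_{\substack{(u,u'):\ uu'\in E(G),\\ u(\tau)=a_i,\ u'(\tau)=a_j}}(x_u\wedge x_{u'}).
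\]
Empty disjunctions are false and are simplified away. The first term makes the circuit satisfiable. Its size is $O(q^{k+1}k^2n^2)$, which is $n^{O(1)}$ when $n$ is large in terms of $k$.

If $u_1,\dots,u_k$ is a clique, then setting these $k$ inputs to true satisfies the circuit: for each $\tau$, choose $a_i=u_i(\tau)$.

Conversely, suppose the circuit is satisfied by a set $U$ of at most $n^{1/(3k)}$ true inputs. The first term is then false. For large $n$ we have $k|U|^2<q$, so evaluation at some $\tau$ is injective on $U$. Take a vector $a$ that satisfies the disjunction for this $\tau$. For each $i$, there is exactly one $u_i\in U$ with $u_i(\tau)=a_i$, and the innermost disjunctions force these vertices to be pairwise adjacent. So $G$ has a $k$-clique.

This is a gap reduction with $\kappa(k)=3k$ and threshold $n^{1/\kappa(k)}$. The statement about $B_E$ and $B_V$ follows from Theorem~\ref{th:known}(3).
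\end{proof}

\begin{lemma}\label{lem:nae}
$\mincsp(B_N)$ is gap-hard.
\end{lemma}

\begin{proof}
Satisfiability of $\mathrm{NAE}^3$ constraints is NP-complete~\cite{Sch}. We can therefore map $(G,k)$ in polynomial time to an instance that is satisfiable exactly when $G$ has a $k$-clique. Repeat each constraint $n$ times. The optimum is $0$ if $G$ has a $k$-clique and at least $n$ otherwise, so we may take $\kappa(k)=2$ and threshold $n^{1/2}$.
\end{proof}

This completes the proof of Theorem~\ref{th:five}, and with it the proof of Theorem~\ref{th:main}.

\begin{thebibliography}{99}\small

\bibitem{AK} P.~Austrin and S.~Khot. A simple deterministic reduction for the gap minimum distance of code problem. \emph{IEEE Trans. Inf. Theory} 60(10), 2014.

\bibitem{BCGR} H.~Bennett, M.~Cheraghchi, V.~Guruswami, and J.~Ribeiro. Parameterized inapproximability of the minimum distance problem over all fields and the shortest vector problem in all $\ell_p$ norms. \emph{SIAM J. Comput.}, 2024.

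\bibitem{BBE} A.~Bhattacharyya, \'E.~Bonnet, L.~Egri, S.~Ghoshal, Karthik C.~S., B.~Lin, P.~Manurangsi, and D.~Marx. Parameterized intractability of Even Set and Shortest Vector Problem. \emph{J. ACM} 68(3), 2021.

\bibitem{BBK} P.~Blagojevi\'c, B.~Bukh, and R.~Karasev. Tur\'an numbers for $K_{s,t}$-free graphs: topological obstructions and algebraic constructions. \emph{Israel J. Math.} 197, 2013.

\bibitem{BELM} \'E.~Bonnet, L.~Egri, B.~Lin, and D.~Marx. Fixed-parameter approximability of Boolean MinCSPs. arXiv:1601.04935v2.

\bibitem{BKN} B.~Bukh, Karthik C.~S., and B.~Narayanan. Applications of random algebraic constructions to hardness of approximation. arXiv:2111.05518, 2021.

\bibitem{DGM} P.~Delsarte, J.-M.~Goethals, and F.~J.~MacWilliams. On generalized Reed--Muller codes and their relatives. \emph{Inf. Control} 16(5), 1970.

\bibitem{DFVW} R.~G.~Downey, M.~R.~Fellows, A.~Vardy, and G.~Whittle. The parametrized complexity of some fundamental problems in coding theory. \emph{SIAM J. Comput.} 29(2), 1999.

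\bibitem{GMSS} O.~Goldreich, D.~Micciancio, S.~Safra, and J.-P.~Seifert. Approximating shortest lattice vectors is not harder than approximating closest lattice vectors. \emph{Inf. Process. Lett.} 71(2), 1999.

\bibitem{GLZ} R.~Gupta, B.~Lin, and X.~Zheng. Tight lower bound for approximating parametrized maximum likelihood decoding under ETH. \emph{CCC} 2026. arXiv:2605.08797.

\bibitem{GLRZ} V.~Guruswami, B.~Lin, X.~Ren, and X.~Zheng. On the approximability of parameterized minimum monotone satisfying assignment. arXiv:2607.06852, 2026.

\bibitem{GR} V.~Guruswami and X.~Ren. ECCC report, 2026. Cited as described in~\cite[Section~1]{HLLO}.

\bibitem{HS} J.~Heintz and C.-P.~Schnorr. Testing polynomials which are easy to compute. \emph{STOC} 1980.

\bibitem{HLLO} S.~Hirahara, B.~Lin, Y.~Liu, and K.~Ogitsuka. Deterministic parameterized inapproximability of the shortest vector and minimum distance problems. arXiv:2611.26273, 2026.

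\bibitem{KSTW} S.~Khanna, M.~Sudan, L.~Trevisan, and D.~P.~Williamson. The approximability of constraint satisfaction problems. \emph{SIAM J. Comput.} 30(6), 2000.

\bibitem{KKPW} E.~J.~Kim, S.~Kratsch, M.~Pilipczuk, and M.~Wahlstr\"om. Flow-augmentation III: Complexity dichotomy for Boolean CSPs parameterized by the number of unsatisfied constraints. arXiv:2207.07422, 2022.

\bibitem{LLL} S.~Li, B.~Lin, and Y.~Liu. Improved lower bounds for approximating parameterized nearest codeword and related problems under ETH. \emph{ICALP} 2024.

\bibitem{Lin} B.~Lin. The parameterized complexity of $k$-Biclique. \emph{SODA} 2015. arXiv:1406.3700.

\bibitem{Man} P.~Manurangsi. Tight running time lower bounds for strong inapproximability of maximum $k$-coverage, unique set cover and related problems (via $t$-wise agreement testing theorem). \emph{SODA} 2020.

\bibitem{Marx} D.~Marx. Completely inapproximable monotone and antimonotone parameterized problems. \emph{J. Comput. Syst. Sci.} 79(1), 2013.

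\bibitem{Sch} T.~J.~Schaefer. The complexity of satisfiability problems. \emph{STOC} 1978.

\bibitem{Song} Z.~Song. Hardness of Euclidean closest vector within $n^{1/2-\epsilon}$ and binary nearest codeword within $n^{1-\epsilon}$. Cryptology ePrint Archive, Paper 2026/1655.

\bibitem{Tan} R.~M.~Tanner. A recursive approach to low complexity codes. \emph{IEEE Trans. Inf. Theory} 27(5), 1981.

\end{thebibliography}

\end{document}
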